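# Efficient estimation in every smooth high-dimensional parametric model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Koltchinskii and Zhilova showed that in the $d$-dimensional Gaussian shift model, functionals of Hölder smoothness $s$ can be estimated at the optimal rate $n^{-1/2}+(d/n)^{s/2}$. We prove that this is the minimax rate in every parametric model whose root density is a bi-Lipschitz $C^s$ map into $L^2$. In each such model, efficient estimation of all $C^s$ functionals is possible if and only if $d=o(n^{1-1/s})$. We impose no tail condition on the score, assume no preliminary estimator, and allow covariates with an unknown distribution. This extends Le Cam's theorem on efficient estimation to growing dimension, with the sharp dimension condition. For infinitely smooth estimating equations, including misspecified logistic regression, we also obtain root-$n$ asymptotic linearity up to $d=n/\mathrm{polylog}(n)$.

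## 1. Introduction

### 1.1 Setting

Let $\Theta$ be the closed unit ball of $\mathbb R^d$ and $U$ the open ball of radius 2. Other radii change only the constants. We observe i.i.d. pairs $X_i=(Z_i,Y_i)$, $i\le n$. The covariate $Z$ has an unknown law $Q$. Given $Z=z$, the response has density $p_\theta(y\mid z)$ with respect to a σ-finite measure $\nu$. An ordinary parametric model is the case of constant $Z$. Put
$$\mu=Q\otimes\nu,\qquad H=L^2(\mu),\qquad \psi_\theta=\sqrt{p_\theta}\in H .$$

We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ for the norm of $H$ and for operator norms. For a random element $\xi$, let $\|\xi\|_q=(\mathbb E\|\xi\|^q)^{1/q}$. If $\xi$ takes values in a Hilbert space, its weak moments are $\|\xi\|_{q,w}=\sup_{\|u\|\le1}\|\langle\xi,u\rangle\|_q$.

Fix $s>1$, and let $k=\lceil s\rceil-1$ and $\rho=\min(s-1,1)$. As in [KZ1], the $C^s$ norm of a map on $U$ is the maximum of the sup norms of its Fréchet derivatives of orders $0,\dots,k$ and the $(s-k)$-Hölder constant of its $k$th derivative. All derivatives are measured in operator norm.

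**Definition.** The model is *$(s,K)$-regular* if

- **(R1)** the map $\theta\mapsto\psi_\theta$ from $U$ to $H$ has $C^s$ norm at most $K$;
- **(R2)** $\|\psi_\theta-\psi_{\theta'}\|\ge|\theta-\theta'|/K$ for all $\theta,\theta'\in U$.

The score is defined by $\langle S_\theta,u\rangle=2\psi_\theta'u/\psi_\theta$, with $S_\theta=0$ where $\psi_\theta=0$. The Fisher information $I_\theta=4(\psi_\theta')^*\psi_\theta'$ has spectrum in $[4K^{-2},4K^2]$. The efficient influence function of $f:U\to\mathbb R$ and its variance are
$$\ell_{f,\theta}=\langle\nabla f(\theta),I_\theta^{-1}S_\theta\rangle,\qquad v_f(\theta)=\langle\nabla f(\theta),I_\theta^{-1}\nabla f(\theta)\rangle .$$
Unless stated otherwise, constants $c,C>0$ depend only on $s$, $K$ and the moment order $q$ in use.

### 1.2 Results

**Theorem 1.** For all $d,n\ge1$ and every $f$ with $\|f\|_{C^s}\le1$, there is an estimator $\hat f$, not depending on $Q$, with the following property. Whenever the model is $(s,K)$-regular and $\theta\in\Theta$,
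$$\Big\|\hat f-f(\theta)-\frac1n\sum_{i=1}^n\ell_{f,\theta}(X_i)\Big\|_2\le C\Big[\frac{(d/n)^{\rho/8}}{\sqrt n}+\Big(\frac dn\Big)^{s/2}\Big].\tag{1}$$
There is a single estimator $\hat\theta$ such that $\hat f=f(\hat\theta)$ for all linear $f$.

**Theorem 2.** The following hold whether or not $Q$ is known.

(a) In every $(s,K)$-regular model,
$$\sup_{\|f\|_{C^s}\le1}\ \inf_T\ \sup_{\theta\in\Theta}\mathbb E_\theta(T-f(\theta))^2\asymp\min\Big\{1,\ \frac1n+\Big(\frac dn\Big)^s\Big\}.$$
Moreover, for some $f$ with $\|f\|_{C^s}\le 1$ and every estimator, the supremum over $\theta$ of the left side of (1) is at least $c\min\{1,(d/n)^{s/2}\}$.

(b) In every $(s,K)$-regular model, if $\|f\|_{C^s}\le1$, $|\theta_*|\le\frac12$ and $0<r\le\frac12$, then
$$\inf_T\sup_{|\theta-\theta_*|\le r}n\,\mathbb E_\theta(T-f(\theta))^2\ge v_f(\theta_*)-C\Big(r^\rho+\frac1{nr^2}\Big).$$

(c) There is $K=K(s)$ such that, for all $d\ge2$ and $n\ge1$, some $(s,K)$-regular model has minimax squared risk at least $c\min\{1,(d/n)^s\}$ for the single coordinate $\theta_d$.

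Consider any sequence of $(s,K)$-regular models. By these theorems, **the efficient expansion is attainable with remainder $o(n^{-1/2})$, uniformly in $f$ and $\theta$, if and only if $d=o(n^{1-1/s})$.** In that case $\sqrt{n/v_f(\theta)}\,(\hat f-f(\theta))$ is asymptotically standard normal, provided $v_f(\theta)$ stays away from zero. Lindeberg's condition follows from Lemma 1(c) below. Part (b) shows that this variance is optimal. Part (c) shows that the smoothness required of the model cannot be reduced, even for linear $f$.

The last result does not need a correctly specified model. It concerns a sequence of problems indexed by $n$, with $K\ge1$ and $b\ge1$ fixed.

**Theorem 3.** Let $X_i$ be i.i.d. with an arbitrary law $P$, and let $g(x,\cdot):U\to\mathbb R^d$ be infinitely differentiable. Suppose that for all $j\ge0$, $t\in U$ and unit vectors $u_i$,
$$\|g^{(j)}(X,t)[u_1,\dots,u_j]\|_{2,w}\le K^{j+1}(j!)^b.$$
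Let $G(t)=\mathbb Eg(X,t)$. Suppose $G(\theta)=0$ for some $\theta\in\Theta$, and that $J=G'(\theta)$ satisfies $\|J^{-1}\|\le K$. Assume that from $o(n)$ of the observations one can compute $\theta_0\in\Theta$ and $\hat J$ such that
$$|\theta_0-\theta|+\|\hat J-J\|\le(\log n)^{-8b}$$
with probability tending to one. If $d\le n/(\log n)^{18b}$, there is an estimator $\hat\theta$ such that, for every sequence of unit vectors $u$,
$$\Big\langle\hat\theta-\theta+\frac1n\sum_{i=1}^nJ^{-1}g(X_i,\theta),\,u\Big\rangle=o_P(n^{-1/2}).$$

### 1.3 Previous work and what is new

For fixed $d$, Le Cam's one-step construction gives efficient estimators in identifiable models whose root density is continuously differentiable in $L^2$, with nonsingular information; see [BKRW, §2.5]. When $d$ grows, the maximum likelihood estimator generally needs $d=o(n^{1/2})$ [P].

Following Ibragimov, Nemirovski and Khasminskii [INK, N], Koltchinskii and Zhilova [KZ1] found the rate of Theorem 2(a) for Gaussian shifts. It was then extended in three directions.

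- *Specific families:* normal models with unknown covariance [KZ2] and log-concave location families [KW].
- *Functionals of a mean:* [ZLZ, CK]. Chang and Kuchibhotla [CK] reach $d\log^2n=o(n)$ for precision matrices and linear regression.
- *Conditional results for general models:* Koltchinskii [K] assumes an estimator of $\theta$ with an accurate Gaussian approximation. Koltchinskii and Li [KL] assume one with error $O(n^{-1/2})$ in every direction. These assumptions were verified for certain exponential families, products of low-dimensional models and covariance models.

In a general model, constructing such an estimator is the main difficulty, because already the coordinates of the maximum likelihood estimator can have bias of order $d/n$. For general smooth estimating equations, the best dimension range I know of is essentially $d\ll n^{2/3}$. Lin, Su, Mou, Ding and Wainwright [L+] obtained it for the jackknife under exponential-type tail conditions. Higher-order influence functions [R+] and higher-order orthogonal moments [BJW, BJNW] cancel bias to any order, but I know of no resulting risk bound valid for all regular models.

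Theorem 1 is the main new result. It replaces these structural assumptions by smoothness in Le Cam's sense and reaches the sharp dimension range. The lower bound in Theorem 2(a) was known under an additional Kullback–Leibler condition [KL], which regular models need not satisfy. Theorem 3 passes from $n^{2/3}$ to $n/\mathrm{polylog}(n)$ for equations with derivatives of all orders.

The results concern the Euclidean norm and are sharp when $K$ does not grow with $d$. They do not contain the Banach-space results of [KZ1], or those of [KW], where equivariance permits rougher densities. I make no claim of computational efficiency.

### 1.4 Examples

**Location families.** Let $p_\theta(y)=\prod_{i\le d}p(y_i-\theta_i)$, where $\sqrt p$ lies in the Sobolev space $W^{s,2}(\mathbb R)$. By Plancherel's theorem, $\psi_\theta$ corresponds to $e^{i\langle\omega,\theta\rangle}$, where $\omega$ has i.i.d. symmetric coordinates with $2s$ finite moments. Then $\|\omega\|_{2s,w}$ is bounded independently of $d$, and Hölder's inequality gives (R1). Also $0\le\mathbb E\cos(t\omega_1)\le e^{-ct^2}$ for $|t|\le4$, which gives (R2).

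This covers Gaussian and Cauchy noise, and compactly supported noise with smooth root density. It also covers $p(y)\propto y^4e^{-y^2}$ for every $s$, although its score has no fifth moment.

**Binary regression with unknown design.** Let $p_\theta(y\mid z)=\Phi(y\langle z,\theta\rangle)$ for $y=\pm1$, with the logistic or probit link $\Phi$. Assume $\|Z\|_{2s,w}\le C$ and $\mathbb EZZ^\top\succeq c\,\mathrm{Id}$. Each derivative of $\sqrt\Phi$ is bounded, which gives (R1). For (R2), take $u=(\theta-\theta')/|\theta-\theta'|$. By the Paley–Zygmund and Markov inequalities, with probability bounded below we have $|\langle Z,u\rangle|\ge c'$ and $|\langle Z,\theta\rangle|+|\langle Z,\theta'\rangle|\le C'$. This gives (R2), so $2s$ moments suffice for efficiency when $d=o(n^{1-1/s})$.

If $Z$ is sub-Gaussian, Theorem 3 applies to the logistic score with $b=3/2$, even under misspecification. For pilots, use the likelihood maximizer over $\Theta$ and the empirical Hessian at that point, computed on separate subsamples of size $n/\log n$. Their errors have the standard order $O_P(\sqrt{d\log n/n})$.

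## 2. Four lemmas

In Sections 2 and 3 the sample is divided into blocks of size $m\ge d$. We write $P_m$ for the empirical mean over a block and $P$ for the true mean, and put
$$\sigma=m^{-1/2},\qquad\varepsilon=\sqrt{d/m}\le1,\qquad\gamma=\varepsilon^{\rho/4}\ge\sqrt\varepsilon .$$
Moment orders satisfy $q\ge2$. Besides symmetrization and contraction, we use these standard facts; see [BLM] for the first three.

- **Bernstein's inequality**, including its moment form: if $|g|\le a$, then $\|(P_m-P)g\|_q\le C_q(\sigma\sqrt{Pg^2}+a/m)$.
- **The VC inequality:** the supremum of $|P_m-P|$ over half-spaces of $\mathbb R^d$ has $L^q$ norm at most $C_q\varepsilon$.
- **Self-bounding:** if $\Omega=\sup_u\sum_ig_u(X_i)$ with $0\le g_u\le a$, then $\mathbb Ee^{\Omega/a}\le e^{2\mathbb E\Omega/a}$. Hence $\|\Omega\|_q\le2\mathbb E\Omega+C_qa$.
- **The trace bound** [AW]: for i.i.d. bounded symmetric $d\times d$ matrices, $\mathbb E\operatorname{tr}\exp(\sum_{i\le m}M_i)\le d\,\|\mathbb Ee^{M_1}\|^m$.

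The first lemma is in the spirit of Glaeser's inequality. It obtains integrability of the score from the fact that $\psi\ge0$.

**Lemma 1.** Let $\theta\in\Theta$, $v\in\mathbb R^d$, $|u|=1$ and $M>0$, and let $g$ be measurable with $|g|\le1$. Then:

(a) $\|(|\psi_\theta'v|-\psi_\theta)_+\|\le2K|v|^{1+\rho}$.

(b) $\|g\,\psi_\theta'u\|\le3K\|g\psi_\theta\|^{\rho/2}$. In particular, $\psi_\theta'u=0$ a.e. on $\{\psi_\theta=0\}$.

(c) $\mathbb E_\theta\langle S_\theta,u\rangle^21\{|\langle S_\theta,u\rangle|>M\}\le CM^{-\rho}$.

*Proof.* Part (a) is trivial for $|v|\ge1$. Otherwise $0\le\psi_{\theta\pm v}=\psi_\theta\pm\psi_\theta'v+R_\pm$ with $\|R_\pm\|\le K|v|^{1+\rho}$, and (a) follows.

Applying (a) to $v=tu$ gives $\|g\psi_\theta'u\|\le\|g\psi_\theta\|/t+2Kt^\rho$ for all $t>0$. Let $t\downarrow\|g\psi_\theta\|^{1/2}$ to get (b). For (c), take $g$ to be the indicator, so that $\|g\psi_\theta\|\le2K/M$. ∎

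Each partial derivative of $\psi$ of order at most $k$ is the a.e. limit of difference quotients with step $2^{-i}$, since their $L^2$ errors are summable. We use these versions, set to zero where the limit fails to exist. They do not depend on $Q$.

**Lemma 2 (pilots).** From two blocks one can compute $\theta_0\in\Theta$ and a symmetric matrix $\hat I$ with spectrum in $[4K^{-2},4K^2]$ such that, for every $q$,
$$\|\theta_0-\theta\|_q\le C\varepsilon,\qquad\|\hat I-I_{\theta_0}\|_q\le C\gamma .$$

*Proof.* We use a Le Cam–Birgé tournament with the test of [BB]. Fix a maximal $\varepsilon$-separated subset of $\Theta$. For $a,b$ in this net, let $g_{ab}=(\psi_b-\psi_a)/(\psi_b+\psi_a)$, with $0/0=0$. Say that $b$ beats $a$ if $P_mg_{ab}\ge0$. Let $\theta_0$ minimize
$$R(a)=\max\{|a-b|:b\text{ beats }a\}.$$
Of any two points one beats the other, so $|\theta_0-a|\le R(a)$ for every $a$.

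Take $a$ within $\varepsilon$ of $\theta$. Put $e=\|\psi_\theta-\psi_a\|$, $D=\|\psi_b-\psi_a\|$ and $\chi=(\psi_a+\psi_b)/2$. Since $\int g_{ab}\chi^2d\mu=0$,
$$Pg_{ab}=\int g_{ab}(\psi_\theta-\chi)^2d\mu+\langle\psi_b-\psi_a,\psi_\theta-\chi\rangle\le(D/2+e)^2-D^2/2+De .$$
Also $Pg_{ab}^2\le(D+e)^2$. If $|a-b|\ge20K^2\varepsilon$, then $e\le D/20$ and $Pg_{ab}\le-D^2/8$. By Bernstein's inequality, such a $b$ beats $a$ with probability at most $\exp(-cd|a-b|^2/\varepsilon^2)$.

At most $(2t+1)^d$ net points lie within $t\varepsilon$ of $a$. Summing over dyadic shells gives $\mathbb P(R(a)\ge t\varepsilon)\le Ce^{-ct^2}$ for $t\ge C$. This proves the first bound.

On the second block compute $\kappa(u)=P_m\min(\langle S_{\theta_0},u\rangle^2,\varepsilon^{-1/2})$. Write the truncated square as an integral of indicators of its level sets, each a union of two half-spaces. Lemma 1(c) then gives
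$$\sup_{|u|=1}|\kappa(u)-\langle I_{\theta_0}u,u\rangle|\le\varepsilon^{-1/2}\big(2\Delta+K|\theta-\theta_0|\big)+C\varepsilon^{\rho/4}.$$
Here $\Delta$ is the half-space discrepancy of the vectors $S_{\theta_0}(X_i)$, and $K|\theta-\theta_0|$ bounds the total variation distance between the two laws. By the VC inequality, the right side has $L^q$ norm at most $C\gamma$.

Let $\hat I$ minimize $\sup_{|u|=1}|\kappa(u)-\langle\hat Iu,u\rangle|$ subject to the spectral constraint. Then $\|\hat I-I_{\theta_0}\|$ is at most twice the left side. ∎

For a linear map $A$ from $\mathbb R^d$ to a Hilbert space, the singular value decomposition and Minkowski's inequality give
$$\|A\zeta\|_q\le\|A\|_{HS}\|\zeta\|_{q,w}.\tag{2}$$

The next lemma says that Gaussian smoothing makes a multi-affine function insensitive, in relative terms, to noise that is small in each direction.

**Lemma 3.** Let $F:(\mathbb R^d)^k\to\mathbb R$ be affine in each argument, and let $\mathbf G=(G_1,\dots,G_k)$ be standard Gaussian. For $\tau>0$, regard $\Phi(\mathbf v)=F(\mathbf v+\tau\mathbf G)$ as an element of $L^2(\mathbf G)$, with norm $\|\cdot\|_G$. If $\zeta_1,\dots,\zeta_k$ are independent and $\|\zeta_i\|_{q,w}\le\lambda\tau$, then
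$$\big\|\,\|\Phi(\mathbf v+\boldsymbol\zeta)-\Phi(\mathbf v)\|_G\big\|_q\le\big((1+\lambda)^k-1\big)\|\Phi(\mathbf v)\|_G .$$

*Proof.* Fix $i$ and write $\Phi(\mathbf v)=w+\tau AG_i$. Here $w$ is a function of the other Gaussian vectors, and $A$ maps $\mathbb R^d$ linearly to such functions. Then $\|\Phi(\mathbf v)\|_G^2=\|w\|_G^2+\tau^2\|A\|_{HS}^2$.

Shifting $v_i$ by $\zeta_i$ adds $A\zeta_i$, which by (2) has $L^q$ norm at most $\lambda\|\Phi(\mathbf v)\|_G$. Perform the shifts one at a time, conditioning on the earlier ones. By induction, the $i$th increment has $L^q$ norm at most $\lambda(1+\lambda)^{i-1}\|\Phi(\mathbf v)\|_G$. Summing proves the claim. ∎

We also need a robust mean, related to the trimmed means of [LM]. It must approximate the *empirical* mean of the good observations to an accuracy far below $\varepsilon$. Let $c_M$ denote clipping to $[-M,M]$. The *$M$-clipped mean* $\hat T$ of $T_1,\dots,T_m\in\mathbb R^d$ is the least-norm minimizer of
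$$v\mapsto\sup_{|u|=1}\Big|\langle v,u\rangle-\frac1m\sum_ic_M(\langle T_i,u\rangle)\Big| .$$

**Lemma 4.** Let $(T_i,T_i')$ be i.i.d. with $T_i'\in\{T_i,0\}$. Suppose that $|T_i|^2\le m\varepsilon$, $\|T_i'\|_{2,w}^2\le B$ and $\mathbb P(T_i\ne T_i')\le\eta$. Then
$$\Big\|\hat T-\frac1m\sum_iT_i'\Big\|_q\le C_{s,B,q}\Big(M\eta+\frac1M+\varepsilon^s+\sqrt\varepsilon\,\sigma\Big).$$

*Proof.* Let $\phi(t)=\sqrt{M^2+t^2}-M$. This function is 1-Lipschitz and satisfies $(|t|-M)_+\le\phi(t)\le t^2/(2M)$. Put
$$\Omega=\sup_{|u|=1}\frac1m\sum_i\phi(\langle T_i',u\rangle),\qquad J=\#\{i:T_i\ne T_i'\}.$$
By the definition of $\hat T$,
$$\Big|\hat T-\frac1m\sum_iT_i'\Big|\le2\Omega+2\min(M,\sqrt{m\varepsilon})\,J/m .$$
Self-bounding gives $\|J\|_q\le2m\eta+C_q$ and $\|\Omega\|_q\le2\mathbb E\Omega+C_q\sqrt\varepsilon\sigma$. It remains to show that $\mathbb E\Omega\le C(1/M+\varepsilon^s)$.

Let $\hat\Sigma=m^{-1}\sum T_i'T_i'^\top$, and let $\Pi$ project onto its eigenvectors with eigenvalue above $\lambda_0=4B+2$. The matrices $T_i'T_i'^\top/(m\varepsilon)$ have spectrum in $[0,1]$, where $e^t\le1+2t$. So the trace bound gives $\mathbb E\operatorname{tr}e^{\hat\Sigma/\varepsilon}\le de^{2B/\varepsilon}$. For $\lambda>\lambda_0$,
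$$\lambda\le2e^{\lambda/(2\varepsilon)}\le2e^{\lambda/\varepsilon}e^{-(2B+1)/\varepsilon}.$$
Hence $\mathbb E\operatorname{tr}(\Pi\hat\Sigma)\le2de^{-1/\varepsilon}$.

Since $0\le\phi''\le1/M$ and $\phi'^2\le2\phi/M$,
$$|\phi(t-a)-\phi(t)|\le\phi(t)/4+3a^2/M .$$
Symmetrize with random signs $e_i$, and apply this inequality with $t=\langle T_i',u\rangle$ and $a=\langle T_i',u-\Pi u\rangle$. The average of $a^2$ over $i$ is at most $\lambda_0$, so
$$\mathbb E\Omega\le\frac B{2M}+2\,\mathbb E\sup_{|u|=1}\frac1m\sum_ie_i\phi(\langle\Pi T_i',u\rangle)+\frac{\mathbb E\Omega}2+\frac{6\lambda_0}M .$$
By contraction, conditionally on the data, the expected supremum is at most
$$\mathbb E\sqrt{\operatorname{tr}(\Pi\hat\Sigma)/m}\le\sqrt2\,\varepsilon e^{-1/(2\varepsilon)}\le C\varepsilon^s.$$
Rearranging completes the proof. ∎

## 3. Proof of Theorem 1

We would like to solve the equation $\mathbb E_\theta S_{\theta_0}=P_mS_{\theta_0}$ by Newton steps, using independent copies of the current estimate to avoid bias. Under (R1), however, $\mathbb E_\theta S_{\theta_0}$ need not exist, and its truncated versions need not have dimension-free derivatives. We therefore use the data to select a region of the sample space on which both $\psi_\theta$ and its estimates are comparable to $\psi_{\theta_0}$, up to a small error.

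### 3.1 Conventions

Condition on the pilots of Lemma 2. Write $\psi=\psi_\theta$, $\psi_0=\psi_{\theta_0}$, $S=S_{\theta_0}$, $I=I_{\theta_0}$, and
$$h=\theta-\theta_0,\qquad\Lambda=1+|h|/\varepsilon+\|\hat I-I\|/\gamma .$$
The notation $a\lesssim b$ means $a\le C\Lambda^Cb$. All moments of $\Lambda$ are bounded, so these factors become constants when we remove the conditioning.

For a Hilbert-valued random element, write $\xi=O(\alpha,\beta)$ if
$$\xi=\zeta+r,\qquad\|\zeta\|_{q,w}\lesssim\alpha,\qquad\|r\|_q\lesssim\beta\qquad\text{for every }q .$$
Here $\zeta$ and $r$ are functions of the same data as $\xi$. They may depend on $\theta$ and $Q$, and $\zeta$ need not be centered. Conditioning gives the following rule.

**(∗)** If $\xi=O(\alpha,\beta)$, and $A$ is a random operator independent of the data underlying $\xi$, with $\|A\|_q\lesssim\lambda$ for all $q$, then $A\xi=O(\lambda\alpha,\lambda\beta)$.

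Following [KL], define the decoupled Taylor polynomial of a Hilbert-valued map $\varphi$ by
$$\mathcal T\varphi(\mathbf v)=\sum_{j=0}^k\frac1{j!}\varphi^{(j)}(\theta_0)[v_1,\dots,v_j],\qquad\mathbf v\in(\mathbb R^d)^k.$$
Suppose $V-h=O(\sigma,\beta)$ with $\beta\le\varepsilon$. By (2), $\|V\|_q\lesssim\varepsilon$. Let $\mathbf V=(V_1,\dots,V_k)$ consist of independent copies of $V$. If $\|\varphi\|_{C^s}\le K$, then
$$\mathcal T\varphi(\mathbf V)-\varphi(\theta)=\varphi'(\theta_0)(V_1-h)+O(\varepsilon\sigma,\ \varepsilon\beta+\varepsilon^s).\tag{3}$$
Indeed, the Taylor remainder at $\mathbf h=(h,\dots,h)$ is at most $K|h|^s$. In each term of degree $j\ge2$, replace $V_i$ by $h$ one argument at a time and apply (∗).

### 3.2 The improvement step

Suppose we have an estimator $V$ with $V-h=O(\sigma,\beta)$, where $\beta\in[\sigma,\varepsilon]$ is known. Put
$$\beta'=\gamma\beta+\varepsilon^s.$$
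From disjoint data, compute three $k$-tuples $\mathbf V^0,\mathbf V^1,\mathbf V^2$ of independent copies of $V$.

Let $F(\mathbf v)=\mathcal T\psi(\mathbf v)-\psi_0$, where $\mathcal T$ is applied to the map $t\mapsto\psi_t$. With $\tau=\sigma/\sqrt\varepsilon$, define pointwise on the sample space
$$N(\mathbf v)(x)=\big(\mathbb E_{\mathbf G}F(\mathbf v+\tau\mathbf G)(x)^2\big)^{1/2}.$$
Since $F$ is multi-affine, Jensen's inequality gives $|F(\mathbf v)|\le N(\mathbf v)$. Use the first tuple to select the region
$$W=\{x:\ N(\mathbf V^0)\le\psi_0/16,\ \ |S|^2\le m\varepsilon\},\qquad\text{and put}\quad T=1_WS .$$
For $i=1,2$, let $\hat\psi_i=\mathcal T\psi(\mathbf V^i)$, and let $a_i$ be $\hat\psi_i$ clipped pointwise to $[0,2\psi_0]$. Set
$$A(z)=\int(Ta_1a_2)(z,y)\,\nu(dy),\qquad\bar V=\tfrac12(V^1_1+V_1^2).$$
On a fresh block, let $\hat T$ be the $(1/\beta')$-clipped mean of the vectors $T(X_i)$. The new estimator is
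$$V^+=\bar V+\hat I^{-1}(\hat T-P_mA).$$

**Proposition 5.** We have $V^+-h=O(\sigma,\beta')$ and
$$\|V^+-h-I_\theta^{-1}P_mS_\theta\|_{2,w}\lesssim\beta'.\tag{4}$$

*Proof.* Let $\bar\psi=\psi1\{\psi\le2\psi_0\}$. Given the pilots, this function is deterministic.

**Step 1: restricting to $W$ loses little information.** Since $\tau\sqrt d=\sqrt\varepsilon$ and $F$ has no constant term, (R1) gives
$$\|N(\mathbf h)\|\lesssim\sqrt\varepsilon,\qquad\|N(\mathbf V^i)\|_q\lesssim\sqrt\varepsilon.$$
We also have the pointwise bounds
$$1_{W^c}\psi_0\le16N(\mathbf V^0)+\frac{|S|\psi_0}{\sqrt{m\varepsilon}},\qquad|a_i-\psi_0|\le N(\mathbf V^i),\qquad|\bar\psi-\psi_0|\le|\psi-\psi_0| .$$
Since $\||S|\psi_0\|^2=\operatorname{tr}I\le4K^2d$, it follows that
$$\|1_{W^c}\psi_0\|_q+\|\chi-\psi_0\|_q\lesssim\sqrt\varepsilon\qquad\text{for }\chi\in\{a_1,a_2,\bar\psi\}.\tag{5}$$

For these $\chi$, define operators from $H$ to $\mathbb R^d$ by $L_\chi\varphi=\int T\chi\varphi\,d\mu$. Put $L=2(\psi_0')^*$, so that $L\psi_0'=I/2$. Then $(L_\chi-L)^*u=2g\,\psi_0'u$, where $g=1_W\chi/\psi_0-1$ takes values in $[-1,1]$. Lemma 1(b) and (5) give
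$$\|L_\chi-L\|_q\lesssim\gamma .\tag{6}$$
Also $\|L_\chi\|\le4K$ surely.

**Step 2: clipping has little effect on $W$.** We construct a random function $E\ge0$ with $\|E\|_q\lesssim\beta'$ such that
$$\max\big(|\psi-\psi_0|,\ |\hat\psi_1-\psi_0|,\ |\hat\psi_2-\psi_0|\big)\le\psi_0/2+E\quad\text{on }W.\tag{7}$$

Write $N_*=N(\mathbf h)$, and decompose $\mathbf V^i=\mathbf h+\boldsymbol\zeta^i+\mathbf r^i$ as in the definition of $O(\sigma,\beta)$. Let $\tilde F$ be $F$ without its linear term. Define pointwise
$$\begin{aligned}\Delta_i&=\|F(\mathbf h+\boldsymbol\zeta^i+\tau\mathbf G)-F(\mathbf h+\tau\mathbf G)\|_G,\\ D_i&=\|\tilde F(\mathbf V^i+\tau\mathbf G)-\tilde F(\mathbf h+\boldsymbol\zeta^i+\tau\mathbf G)\|_G .\end{aligned}$$
The triangle inequality gives $|N(\mathbf V^i)-N_*|\le\Delta_i+D_i+|\psi_0'r_1^i|$. Therefore
$$|N(\mathbf V^i)-N_*|\le N_*/2+\psi_0/16+E_i,\tag{8}$$
where
$$E_i=(\Delta_i-N_*/2)_++D_i+(|\psi_0'r^i_1|-\psi_0/16)_+ .$$
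We bound these three terms in turn.

1. Lemma 3, applied at each $x$, gives $\|\Delta_i(x)\|_q\lesssim\sqrt\varepsilon N_*(x)$ for all $q$. In particular $\Delta_i=0$ where $N_*=0$. Elsewhere, $(\Delta_i-N_*/2)_+\le\Delta_i(2\Delta_i/N_*)^{2s-1}$. So at each $x$ this term has $L^q$ norm $\lesssim\varepsilon^sN_*(x)$. Minkowski's integral inequality gives $\|(\Delta_i-N_*/2)_+\|_q\lesssim\varepsilon^s$.

2. Telescope the difference defining $D_i$. Each resulting term has one argument $r_j^i$ and at least one other argument, and all the other arguments have moments $\lesssim\sqrt\varepsilon$. Fubini's theorem, (R1) and Hölder's inequality give $\|D_i\|_q\lesssim\sqrt\varepsilon\beta$.

3. By Lemma 1(a) with $v=16r_1^i$, the last term has $H$-norm at most $C|r_1^i|^{1+\rho}$. Its moments are therefore $\lesssim\beta^{1+\rho}\le\gamma\beta$.

Thus $\|E_i\|_q\lesssim\beta'$. On $W$, inequality (8) with $i=0$ yields $N_*\le\psi_0/4+2E_0$. Using (8) again, for $i=1,2$,
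$$N(\mathbf V^i)\le\psi_0/2+3E_0+E_i\quad\text{on }W.$$
Finally, $|\psi-\psi_0|\le N_*+|R|$, where $R=\psi-\mathcal T\psi(\mathbf h)$ satisfies $\|R\|\lesssim\varepsilon^s$. So (7) holds with $E=3E_0+E_1+E_2+|R|$.

On $W\cap\{\psi>2\psi_0\}$, inequality (7) gives $\psi\le\frac34\psi+E$. We conclude that
$$|a_i-\hat\psi_i|\le E,\qquad|\psi-\bar\psi|\le4E\qquad\text{on }W.\tag{9}$$

**Step 3: the population correction.** Put $T'=T1\{\psi\le2\psi_0\}$. By (9),
$$\begin{aligned}PT'-PA&=\int T(\bar\psi^2-a_1a_2)\,d\mu=L_{a_2}(\bar\psi-a_1)+L_{\bar\psi}(\bar\psi-a_2)\\&=L_{a_2}(\psi-\hat\psi_1)+L_{\bar\psi}(\psi-\hat\psi_2)+O(0,\beta').\end{aligned}$$
The operator $L_{a_2}$ is independent of the data underlying $\mathbf V^1$, and $L_{\bar\psi}$ is independent of the data underlying $\mathbf V^2$. By (3), $\hat\psi_i-\psi=O(\sigma,\beta+\varepsilon^s)$. By (6) and (∗), replacing both operators by $L$ therefore costs $O(\gamma\sigma,\beta')$. Applying (3) again, with $L\psi_0'=I/2$, we obtain
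$$PT'-PA=-I(\bar V-h)+O(\gamma\sigma,\beta').\tag{10}$$

**Step 4: the fresh block.** Condition on the three tuples. For unit $u$ we have $P\langle T',u\rangle^2\le16K^2$, and (9) gives $\mathbb P(T\ne T')\le16\|E\|^2$. Apply Lemma 4 with $M=1/\beta'$ and integrate over the tuples. Since $\sqrt\varepsilon\sigma\le\beta'$,
$$\hat T=P_mT'+O(0,\beta').\tag{11}$$
Bernstein's inequality gives $(P_m-P)T'=O(\sigma,0)$.

Next we treat $A$, which satisfies $|A|\le4\sqrt{m\varepsilon}$. Differentiating the identity $\int\psi_t^2d\nu=1$ in $L^1(Q)$ gives $\int\psi_0\,\psi_0'u\,d\nu=0$ for a.e. $z$. Hence
$$\langle A(z),u\rangle=2\int g\,\psi_0\,\psi_0'u\,d\nu,\qquad\text{where now } g=1_Wa_1a_2/\psi_0^2-1\in[-1,3].$$
By Cauchy–Schwarz and Lemma 1(b), $(P\langle A,u\rangle^2)^{1/2}\le2\|g\psi_0'u\|\le C\|g\psi_0\|^{\rho/2}$. Moreover,
$$|g\psi_0|\le1_{W^c}\psi_0+2|a_1-\psi_0|+|a_2-\psi_0|.$$
So (5) and Bernstein's inequality give
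$$(P_m-P)A=O(\gamma\sigma,0).\tag{12}$$

**Step 5: conclusion.** Combine (10)–(12), using $\|\mathrm{Id}-\hat I^{-1}I\|\lesssim\gamma$ and $\bar V-h=O(\sigma,\beta)$:
$$V^+-h=\hat I^{-1}(P_m-P)T'+O(\gamma\sigma,\beta').$$
This proves $V^+-h=O(\sigma,\beta')$.

For (4), note that $PS_\theta=0$ and $\|\hat I^{-1}-I_\theta^{-1}\|\lesssim\gamma$. For unit $u$,
$$\big(P\langle T'-S_\theta,u\rangle^2\big)^{1/2}=\|L_{\bar\psi}^*u-2\psi_\theta'u\|\le\|L_{\bar\psi}-L\|+2K|h|^\rho .$$
By (6), it follows that
$$\|\hat I^{-1}(P_m-P)T'-I_\theta^{-1}P_mS_\theta\|_{2,w}\lesssim\gamma\sigma\le\beta'.\qquad∎$$

### 3.3 Iteration

Start with $V=0$, for which $V-h=O(\sigma,\varepsilon)$. Put $\beta_l=\max(\gamma^l\varepsilon,\varepsilon^s,\sigma)$. Then $\beta_l\in[\sigma,\varepsilon]$ and $\gamma\beta_l+\varepsilon^s\le2\beta_{l+1}$. So $l$ applications of Proposition 5 give $V-h=O(\sigma,\beta_l)$.

For $l=\lceil4(s-1)/\rho\rceil$ we have $\beta_l=\max(\varepsilon^s,\sigma)$. One more application gives an estimator with
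$$V-h=O(\sigma,\beta_l),\qquad\|V-h-I_\theta^{-1}P_mS_\theta\|_{2,w}\lesssim\gamma\sigma+\varepsilon^s .$$

Take $k$ independent copies of this estimator and set $\tilde f=\mathcal Tf(\mathbf V)$. Apply (3), use $|\nabla f(\theta_0)-\nabla f(\theta)|\le|h|^\rho$, and integrate over the pilots. This gives
$$\|\tilde f-f(\theta)-P_m\ell_{f,\theta}\|_2\le C(\gamma\sigma+\varepsilon^s),\tag{13}$$
where $P_m$ refers to the last block used by $V_1$.

The construction uses a number $B_s$ of blocks that depends only on $s$. Take $m=\lfloor n/B_s\rfloor$. If $m<d$, then $d/n>1/B_s$ and (1) holds for $\hat f=f(0)$.

Otherwise, let $\hat f$ be the average of $\tilde f$ over the $n$ cyclic shifts of the sample. The average of $P_m\ell_{f,\theta}$ over these shifts is $n^{-1}\sum_i\ell_{f,\theta}(X_i)$. So (13) and the triangle inequality give (1). For linear $f$ we have $\hat f=f(\hat\theta)$, where $\hat\theta$ is the corresponding average of $\theta_0+V_1$. ∎

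## 4. Proof of Theorem 2

**(a)** The upper bound follows from Theorem 1 and $|f|\le1$.

The total variation distance between the laws of the sample at $\theta$ and $\theta'$ is at most $\sqrt n\|\psi_\theta-\psi_{\theta'}\|\le K\sqrt n|\theta-\theta'|$. A two-point argument with $f(\theta)=\theta_1/2$ therefore gives the lower bound $c/n$.

For the other term we use bump functions as in [N, KZ1]. A colouring argument replaces the Kullback–Leibler bound. Put
$$\delta=\frac{\min(1,\sqrt{d/n})}{4K},\qquad\theta_\omega=\frac{\delta\omega}{\sqrt d},\qquad\omega\in\{\pm1\}^d.$$
Draw $\omega$ uniformly and then draw the sample $\mathbf X$ at $\theta_\omega$. Let $\mathsf H$ denote entropy in bits and $h_2$ the binary entropy function.

Neighbouring vertices give laws at total variation distance at most $\frac12$, so every test between them has average error at least $\frac14$. Since $h_2(p)\ge2\min(p,1-p)$,
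$$\mathsf H(\omega\mid\mathbf X)\ge\sum_i\mathsf H(\omega_i\mid\mathbf X,\omega_{-i})\ge d/2 .$$

Colour the cube greedily so that distinct vertices of the same colour have Hamming distance greater than $d/32$. The number of colours is at most the size of a Hamming ball of radius $d/32$, hence at most $2^{h_2(1/32)d}\le2^{d/4}$. Therefore
$$\sum_i\mathsf H(\omega_i\mid\mathbf X,\text{colour})\ge\mathsf H(\omega\mid\mathbf X)-d/4\ge d/4 .$$
So there are an index $i$ and a colour class $\mathcal C$ with $\mathsf H(\omega_i\mid\mathbf X,\omega\in\mathcal C)\ge\frac14$. By Fano's inequality, every guess of $\omega_i$ errs with probability at least $1/32$ when $\omega$ is uniform on $\mathcal C$.

The points $\theta_\omega$, $\omega\in\mathcal C$, are $\delta/3$-separated. Fix a smooth function $\phi$ supported in $[-0.01,0.01]$ with $\phi(0)=1$, and let
$$f(\theta)=c_s\delta^s\sum_{\omega\in\mathcal C}\omega_i\,\phi\big(|\theta-\theta_\omega|^2/\delta^2\big).$$
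The summands have disjoint supports, so $\|f^{(j)}\|\le Cc_s\delta^{s-j}$ for $j\le k+1$. Interpolating between orders $k$ and $k+1$ gives $\|f\|_{C^s}\le1$ for small $c_s$.

Since $f(\theta_\omega)=c_s\delta^s\omega_i$, the sign of any estimator is a guess of $\omega_i$. Its maximal squared risk on these points is thus at least $c_s^2\delta^{2s}/32$. At these points $\nabla f=0$, so $\ell_{f,\theta}=0$. This also proves the assertion about (1).

**(b)** We use the van Trees argument [GL]. We may assume that $T$ is bounded and $\nabla f(\theta_*)\ne0$. Let $u$ be the unit vector in the direction of $I_{\theta_*}^{-1}\nabla f(\theta_*)$. For $|t|\le r$ put
$$\theta_t=\theta_*+tu,\qquad w(t)=r^{-1}\cos^2\frac{\pi t}{2r},\qquad\Psi_t=\sqrt{w(t)}\,\psi_{\theta_t}^{\otimes n}.$$
The function $t\mapsto\int(T-f(\theta_t))\Psi_t^2\,d\mu^{\otimes n}$ vanishes at $\pm r$. Integrating its derivative and applying Cauchy–Schwarz gives
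$$n\int\mathbb E_{\theta_t}(T-f(\theta_t))^2w\,dt\ge\frac{\big(\int\langle\nabla f(\theta_t),u\rangle w\,dt\big)^2}{\int\langle I_{\theta_t}u,u\rangle w\,dt+\pi^2/(nr^2)}.$$
Both inner products differ from their values at $t=0$ by at most $Cr^\rho$, and the denominator is at least $4K^{-2}$. Since $\langle\nabla f(\theta_*),u\rangle^2/\langle I_{\theta_*}u,u\rangle=v_f(\theta_*)$, the claim follows.

**(c)** Let $f$ be the functional from (a) for the Gaussian location model in dimension $d-1$. For $\theta=(\vartheta,t)$, let the observation have law $\mathcal N((\vartheta,t-f(\vartheta)),\mathrm{Id})$. This is a bi-Lipschitz $C^s$ reparametrization of the Gaussian location model, so it is $(s,K(s))$-regular.

At the parameters $(\vartheta_\omega,f(\vartheta_\omega))\in\Theta$, the last coordinate of the observation is pure noise. Estimating $t$ there is the same as estimating $f(\vartheta)$, so the bound from (a) applies. ∎

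## 5. Proof of Theorem 3

We estimate the tree expansion of the root of $G$. Rooted trees are used to construct orthogonal moments in [BJNW]. The point here is a variance bound uniform in the dimension.

Condition on the pilots, on the event that they are accurate. Put $L=\lceil\log n\rceil$, $\delta=(\log n)^{-8b}$ and $h=\theta-\theta_0$. Divide the remaining observations into $L$ blocks of size $m$, and let $\sigma=m^{-1/2}$. For large $n$ we have $\sigma\sqrt d\le\delta$.

Define multilinear maps
$$A_j=1_{\{j=1\}}\mathrm{Id}-\hat J^{-1}G^{(j)}(\theta_0)/j!,\qquad0\le j<L.$$
The moment assumptions justify differentiation under the expectation. Let $\hat A_j$ be the version of $A_j$ in which the expectation is replaced by a block average.

Take $B=C_0L^{b-1}$ with $C_0=C_0(K,b)$ large. Put $w_j=2B^{j+1}\delta$ for $j\le1$, and $w_j=2B^{j+1}$ for $j\ge2$. The assumptions give, for unit vectors $u_i$,
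$$\|A_j\|\le w_j/2,\qquad\|(\hat A_j-A_j)[u_1,\dots,u_j]\|_{2,w}\le\sigma B^{j+1}.\tag{14}$$
By (2), it follows that $\|\hat A_j[u_1,\dots,u_j]\|_2\le w_j$.

**The expansion.** Consider ordered rooted trees in which every vertex has fewer than $L$ children. If the root of $t$ has subtrees $t_1,\dots,t_j$, define recursively $h_t=A_j[h_{t_1},\dots,h_{t_j}]$.

There are at most $4^l$ trees with $l$ vertices. In each of them, at least $(l+1)/2$ vertices have at most one child. Give a vertex with $j$ children the weight $w_j$. The product of the weights is then at most $(2B^2)^l\delta^{(l+1)/2}$. With $\lambda=8B^2\sqrt\delta\to0$, we get
$$\sum_{|t|=l}|h_t|\le\lambda^l\sqrt\delta.$$

Thus $h_*=\sum_th_t$ converges absolutely and $|h_*|\le\sqrt\delta$. It is a fixed point of $\Gamma(v)=\sum_{j<L}A_j[v,\dots,v]$. On the ball of radius $\sqrt\delta$ we have $\|\Gamma'\|\le CB^3\sqrt\delta\le\frac12$. Since $G(\theta)=0$, Taylor's formula gives $|h-\Gamma(h)|\le B^{L+1}\delta^L\le\lambda^L$. Hence $|h-h_*|\le2\lambda^L$, and
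$$\Big|h-\sum_{|t|\le L}h_t\Big|\le3\lambda^L=o(1/n).\tag{15}$$

**The estimator.** For $|t|\le L$, number the vertices of $t$. Define $\hat h_t$ in the same way as $h_t$, using at the $i$th vertex the map $\hat A_j$ computed from block $i$.

Pass from $h_t$ to $\hat h_t$ one vertex at a time, treating children before parents. When a vertex is treated, the maps at its ancestors are still deterministic. The increment in direction $u$ therefore has the form
$$\langle u',(\hat A_j-A_j)[v_1,\dots,v_j]\rangle,$$
where $u'$ and the $v_i$ are independent of that vertex's block. Here $|u'|$ is at most the product of the operator norms at the ancestors and the norms of the values of their other subtrees.

Disjoint subtrees are independent. By induction, the value of each has $L^2$ norm at most the product of its weights. So by (14), the increment has $L^2$ norm at most $\sigma B^{j+1}$ times the product of the weights of all other vertices. For a tree with $l$ vertices, this is at most $\sigma(2B^2)^l\delta^{(l-1)/2}$. Therefore
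$$\Big\|\sum_{2\le|t|\le L}(\hat h_t-h_t)\Big\|_{2,w}\le8B^2\sigma\sum_{l\ge2}l\lambda^{l-1}\le CB^4\sqrt\delta\,\sigma=o(n^{-1/2}).\tag{16}$$

The one-vertex tree contributes $\hat A_0-A_0=-\hat J^{-1}(P_m-P)g(\cdot,\theta_0)$. In the norm $\|\cdot\|_{2,w}$, this differs from $-J^{-1}P_mg(\cdot,\theta)$ by at most $C\delta\sigma=o(n^{-1/2})$.

Let $\hat\theta$ be the average of $\theta_0+\sum_{|t|\le L}\hat h_t$ over the $L$ cyclic relabellings of the blocks. The linear term becomes an average over $Lm=n-o(n)$ observations. In each direction it differs from the full average by $o_P(n^{-1/2})$. Together with (15) and (16), this proves the theorem. ∎
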